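\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[mathscr]{euscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\bs}[1]{{\boldsymbol #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathrm e}
\newcommand{\id}{\mathbf 1}
\newcommand{\de}{\mathop{}\!\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nb}{\overline\nabla}
\DeclareMathOperator{\dist}{dist}

\title[Probability of weak solutions to the Boltzmann equation]
{Asymptotic probability of arbitrary weak solutions to the homogeneous Boltzmann equation}
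\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the large deviations of Kac's model, for hard spheres and cutoff hard potentials, at every speed smaller than the number of particles. The initial configuration is only required to have bounded energy per particle, and the upper and lower bounds match on all paths. The cost is finite only on weak solutions to the Boltzmann equation. It is the cost of gathering on one particle the energy that appears later, plus the cost of shielding this particle. We deduce a full large deviation principle for independent initial velocities with stretched exponential tails. A key ingredient, valid also without cutoff, is that a weak solution is determined by its initial datum and its energy profile.
\end{abstract}

\maketitle

\section{Introduction}

In Kac's model the velocities of $N$ particles change through random binary collisions that preserve momentum and energy. Its law of large numbers is the homogeneous Boltzmann equation \cite{Sz,MM,No}. The theory of large deviations asks with which probability, and by which mechanism, this law fails.

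The results in the literature concern probabilities that are exponentially small in $N$. On this scale L\'eonard \cite{Le} proved an upper bound, and matching lower bounds on a class of energy conserving paths are given in \cite{He,BBBC2}. See \cite{Re,BBBO} for other stochastic models, \cite{BBBH} for long times, and \cite{BGSS} for Newtonian hard spheres.

The limiting equation is
\begin{equation}\label{hb}
\partial_tf_t(v)=\int_{\R^d}\de v_*\int_{\bb S_{d-1}}\de\omega\,B(v-v_*,\omega)\big(f_t(v')f_t(v_*')-f_t(v)f_t(v_*)\big).
\end{equation}
We take $B$ homogeneous of degree $\gamma\in(0,1]$ in $v-v_*$; for hard spheres $\gamma=1$. We call $\mc E(t)=\int f_t|v|^2\de v$ the energy profile. With angular cutoff, $\mc E$ cannot decrease, and exactly one solution keeps it constant \cite{MW,Lu,LM}. Wennberg \cite{W} and Lu and Wennberg \cite{LuW} found other solutions, which receive energy from infinite velocities.

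Heydecker \cite{He} and Basile, Benedetto, Bertini and Caglioti \cite{BBBC2} showed that Kac's model can follow such solutions. For independent initial velocities with Gaussian tails, the probability computed in \cite{BBBC2} is $\exp\{-cN(\mc E(T)-\mc E(0))\}$. This is the probability that the additional energy is present at time zero. The dynamical part of the rate function vanishes on every weak solution compatible with the total energy. The estimates at speed $N$ therefore do not say which solution is observed from a given configuration, nor how unlikely the others are. Moreover, the lower bounds in \cite{He,BBBC2} hold for special profiles, and only for a set of solutions with that profile or for one solution obtained by compactness.

We compute the probability of every weak solution, from every initial configuration. Let $e$ be the limiting energy per particle, which may exceed the energy of the limiting velocity distribution. Let $\pi$ be a weak solution starting from this distribution, with $\mc E\le e$. Our main result, Theorem~\ref{main}, says that the empirical measure $\pi^N$ satisfies
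\begin{equation}\label{informal}
-\log\bb P\big(\pi^N\approx\pi\big)\simeq k\log\frac Nk+\kappa N^{\gamma/2}\int_0^T\big(e-\mc E(t)\big)^{\gamma/2}\de t.
\end{equation}
Here $\kappa$ is the angular integral of the kernel, and $k$ is the least number of particles that initially carry the energy $N(e-\mc E(0^+))$. The precise statement is a large deviation principle, with no restriction on the paths, at every speed $o(N)$. The speed $N$ itself is not considered here.

The two terms in \eqref{informal} describe the optimal strategy. In a vanishing time the $k$ particles collide among themselves and pass their energy to a single one. This particle then avoids collisions, except for the few by which it releases energy at the prescribed times. For hard spheres the two costs are comparable when $k$ is of order $\sqrt N/\log N$. In particular, deviations from the law of large numbers always have probability at most $\exp\{-cN^{\gamma/2}\}$, and the exponent $\gamma/2$ is optimal.

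We next take independent initial velocities with tail $\exp\{-c_m|v|^\alpha\}$, $\alpha<2$, to which the results in \cite{He,BBBC2} do not apply. We prove a full large deviation principle at speed $N^{\alpha/2}$, in which the solutions with increasing energy are the only deviations of finite cost. Their timing is free if $\alpha>\gamma$, it has a finite price if $\alpha=\gamma$, and it is forced if $\alpha<\gamma$.

The strategy above controls only the energy, so the lower bound requires a uniqueness theorem for solutions that do not conserve it. We prove that for each initial datum and each non-decreasing, left-continuous profile there is exactly one weak solution, and that it depends continuously on both. The energy is thus a boundary condition at infinite velocity. This result also covers the inverse power law hard potentials without cutoff. For them, the uniqueness theorems in \cite{DM,FM,He2} concern constant energy and need further moments.

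Several tools are borrowed. The solutions are constructed as in \cite{LuW,BBBC2}, and the monotonicity of the energy is proved as in \cite{Lu,MW}. The uniqueness proof uses the dual linearized equation, as in Norris \cite{No}, Tanaka's coupling \cite{Ta,FM,He2} together with Povzner's inequality, and the tagged fragment of fragmentation theory \cite{Be}. Fast particles are frozen in \cite{He,BBBC2}, and energies are merged in pairs, for a discrete model, in \cite{BBBC1}.

Section~\ref{s2} contains the classification of weak solutions. The large deviation principle is stated in Section~\ref{s3} and proved in Sections~\ref{s4} and~\ref{s5}. Section~\ref{s6} treats independent initial velocities.

\section{Weak solutions with prescribed energy profile}\label{s2}

Fix $d\ge2$, $T>0$ and $\gamma\in(0,1]$. Set $\zeta(v)=|v|^2$ and $\jb v=(1+|v|^2)^{1/2}$. Let $\ms P$ be the set of probabilities on $\R^d$. We metrize weak convergence by $\dist(\mu,\nu)=\sup\{\mu(\phi)-\nu(\phi):|\phi|\le1,\ |\nabla\phi|\le1\}$.

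For $\omega\in\bb S_{d-1}$ let $P_\omega$ be the orthogonal projection on $\omega$, and let $P_\omega^\perp=I-P_\omega$. The collision rule and the kernel are
\begin{equation}\label{rule}
(v,v_*)\mapsto\big(P_\omega^\perp v+P_\omega v_*,\,P_\omega v+P_\omega^\perp v_*\big),\qquad
B(z,\omega)=|z|^\gamma\,b\Big(\frac{|z\cdot\omega|}{|z|}\Big),
\end{equation}
where $z=v-v_*$ and $b\ge0$ is measurable. Let $\xi$ be the shorter of $P_\omega z$ and $P^\perp_\omega z$. Up to their order, the outgoing velocities are $v'=v-\xi$ and $v_*'=v_*+\xi$. Define $\theta\in[0,\pi/4]$ by
\[
|\xi|=|z|\sin\theta,\qquad|z-\xi|=|z|\cos\theta .
\]
We write $\de\beta=b(|z\cdot\omega|/|z|)\de\omega$. The distribution of $\theta$ under $\beta$ is absolutely continuous and does not depend on $z$. In this section we require only the following.

\begin{assumption}\label{ass1}
$0<\int(\sin\theta)^{1-\gamma}\de\beta<+\infty$.
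\end{assumption}

This holds for all nonzero kernels with angular cutoff, in particular for hard spheres, where $\gamma=1$ and $b(x)=x/2$. It also holds for inverse power law hard potentials, for which the density of $\theta$ behaves as $\theta^{-1-(1-\gamma)/2}$ near zero. Set
\[
\nb\phi=\phi(v')+\phi(v_*')-\phi(v)-\phi(v_*),\qquad\mc A\phi(v,v_*)=|z|^\gamma\int\nb\phi\,\de\beta .
\]
If $\phi$ is bounded and Lipschitz, then $|\nb\phi|\le C(|z|\sin\theta)^{1-\gamma}$, so $|\mc A\phi|\le C|z|$.

\begin{definition}
A \emph{weak solution} to \eqref{hb} is a path $\pi\in C([0,T];\ms P)$ whose \emph{energy profile} $\mc E(t)=\pi_t(\zeta)$ is bounded and such that
\begin{equation}\label{weak}
\pi_t(\phi)=\pi_0(\phi)+\frac12\int_0^t\pi_s\otimes\pi_s(\mc A\phi)\de s
\end{equation}
for all $t\in[0,T]$ and all bounded Lipschitz $\phi$. The set of weak solutions with $\mc E\le e$ is denoted by $\ms W_e$.
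\end{definition}

\begin{theorem}\label{class}
Under Assumption~\ref{ass1} the following statements hold.
\begin{itemize}
\item[(i)] The profile of a weak solution is non-decreasing and left-continuous. Conversely, let $\mu\in\ms P$ and let $\mc E\colon[0,T]\to[0,+\infty)$ be non-decreasing and left-continuous, with $\mc E(0)=\mu(\zeta)$. There is exactly one weak solution with initial datum $\mu$ and profile $\mc E$.
\item[(ii)] The set $\ms W_e$ is compact in $C([0,T];\ms P)$. The map $\ms W_e\ni\pi\mapsto(\pi_0,\mc E)\in\ms P\times L^1(0,T)$ is a homeomorphism onto its image.
\item[(iii)] There are $\varsigma=\varsigma(\gamma)>0$ and $C=C(e,T,B)$ such that, for $\pi,\tilde\pi\in\ms W_e$,
\[
\sup_{t\le T}\dist(\pi_t,\tilde\pi_t)\le C\Big(|\pi_0-\tilde\pi_0|(1+\zeta)+\|\mc E-\tilde{\mc E}\|_{L^1}\Big)^\varsigma .
\]
\end{itemize}
\end{theorem}

In the rest of this section constants may depend on $e$, $T$, $B$ and $d$.

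\subsection*{Collisions at large velocities}
For $q\in[1,3]$ let $X_q$ be the space of locally Lipschitz functions with $\phi(0)=0$ and $[\phi]_q<+\infty$, where
\[
[\phi]_q=\operatorname*{ess\,sup}_v\frac{|\nabla\phi(v)|}{\jb v^{q-1}},\qquad|\phi|_q=\sup_v\frac{|\phi(v)|}{1+|v|^q}.
\]
We separate the collisions with a particle at rest from a remainder:
\[
\mc F\phi(v)=\mc A\phi(v,0),\qquad\mc R\phi(v,v_*)=\mc A\phi(v,v_*)-\mc F\phi(v)-\mc F\phi(v_*).
\]
Thus $\frac12\pi_s\otimes\pi_s(\mc A\phi)=\pi_s(\mc F\phi)+\frac12\pi_s\otimes\pi_s(\mc R\phi)$, and $\mc F\zeta=0$, $\mc R\zeta=0$.

\begin{lemma}\label{l:rem}
Let $\phi\in X_q$ and $M=\max\{\jb v,\jb w,\jb{v_*}\}$. Then
\begin{align}
|\mc A\phi(v,v_*)-\mc A\phi(w,v_*)|&\le C[\phi]_q|v-w|^\gamma M^q,\label{hold}\\
|\mc R\phi(v,v_*)|&\le C[\phi]_q\big(\jb v\jb{v_*}^q+\jb v^q\jb{v_*}\big).\label{rem}
\end{align}
\end{lemma}

\begin{proof}
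Let $\tilde z=w-v_*$. We may assume $z\neq0$. Let $O$ be the rotation, in a plane containing $z$ and $\tilde z$, that takes the direction of $z$ to that of $\tilde z$; let $O=I$ if $\tilde z=0$. Then $S=|\tilde z|O/|z|$ satisfies $Sz=\tilde z$ and $\|S-I\|=|v-w|/|z|$. Couple the collision $(v,v_*,\omega)$ with $(w,v_*,O\omega)$. This preserves $\beta$ and $\theta$, and it replaces $\xi$ by $S\xi$. Hence the outgoing velocities $w',w'_*$ of the second collision satisfy
\begin{equation}\label{coup}
|w'-v'|\le|v-w|\cos\theta,\qquad|w_*'-v_*'|\le|v-w|\sin\theta .
\end{equation}
Let $[\phi]_q=1$. For both collisions $|\nb\phi|\le CM^q\sin\theta$. By \eqref{coup} the two values differ by at most
\[
CM^{q-1}\min\{|v-w|,M\sin\theta\}\le CM^{q-\gamma}|v-w|^\gamma(\sin\theta)^{1-\gamma}.
\]
Since $\big||z|^\gamma-|\tilde z|^\gamma\big|\le|v-w|^\gamma$, this gives \eqref{hold}. For \eqref{rem}, assume by symmetry $|v|\le|v_*|$ and apply \eqref{hold} to $\mc A\phi(v,v_*)-\mc A\phi(0,v_*)$ and to $\mc A\phi(v,0)-\mc A\phi(0,0)$.
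\end{proof}

If $\phi=\zeta u$, then $\mc F\phi=|v|^{2+\gamma}\mc Gu$, where, with $z=v$,
\[
\mc Gu(v)=\int\big[\cos^2\!\theta\,u(v-\xi)+\sin^2\!\theta\,u(\xi)-u(v)\big]\de\beta .
\]
This is a Markov generator whose jumps decrease $|v|$. It commutes with rotations and dilations. For $u=(R+|v|)^{-\ve}$, with $R>0$ and $\ve\in(0,1]$, we have
\begin{equation}\label{bar}
\cos^2\!\theta\,u(v-\xi)+\sin^2\!\theta\,u(\xi)-u(v)\ge c_\ve\sin^2\!\theta\,|v|^{-\ve}\,\id_{|v|\ge R}.
\end{equation}
Indeed, $u$ decreases in $|v|$, and $R+|\xi|\le\frac78(R+|v|)$ when $|v|\ge R$. We shall often use
\[
\psi_R(v)=|v|^2(R+|v|)^{-\gamma},\qquad[\psi_R]_2\le2R^{-\gamma}.
\]
For $L\ge1$ let $\chi_L(v)=\min\{1,(2-|v|/L)^+\}$, so that $[\chi_L\phi]_q\le C[\phi]_q$.

\begin{lemma}\label{l:apriori}
The profile of $\pi\in\ms W_e$ is non-decreasing and left-continuous. The map $t\mapsto\pi_t$ is $C$-Lipschitz for the Wasserstein distance $W_1$. For $R\ge1$,
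\begin{equation}\label{tail}
\int_0^T\pi_t\big(\zeta\id_{|v|\ge R}\big)\de t\le CR^{-\gamma}.
\end{equation}
In particular, $\int_0^T\pi_t(\jb v^q)\de t\le C_q$ for $q<2+\gamma$.
\end{lemma}

\begin{proof}
If $|\nabla\phi|\le1$, then $|\mc A\phi|\le C|z|^{1+\gamma}$. This gives the Lipschitz bound. By truncation with $\chi_L$, equation \eqref{weak} extends to $X_{2-\gamma}$, which contains $\psi_R$. By \eqref{bar}, $\mc F\psi_R\ge c\,\zeta\id_{|v|\ge R}$. Since $0\le\psi_R\le R^{-\gamma}\zeta$, the bound \eqref{tail} follows from \eqref{rem}.

As $R\uparrow\infty$ we have $R^\gamma\psi_R\uparrow\zeta$, and $\mc R(R^\gamma\psi_R)\to0$ pointwise, with the domination \eqref{rem}. Since $\mc F\psi_R\ge0$, the profile is non-decreasing. It is also lower semicontinuous, hence left-continuous.
\end{proof}

\subsection*{The energy as a boundary term}
Fix $p=2+\gamma/3$. Let $\mc D$ be the space of $\phi\in X_p$ for which $\|\phi\|_{\mc D}=[\phi]_p+|\mc F\phi|_p$ is finite. Its elements turn out to be asymptotically quadratic. Set
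\[
h_b=-\int\big[\cos^2\!\theta\log\cos\theta+\sin^2\!\theta\log\sin\theta\big]\de\beta\in(0,+\infty).
\]

\begin{lemma}\label{l:limit}
If $\phi\in\mc D$, then $|\phi|_2\le C\|\phi\|_{\mc D}$ and $\ell(\phi)=\lim_{|v|\to\infty}\phi(v)/|v|^2$ exists. If $\phi$ vanishes on the unit ball, then
\begin{equation}\label{ell}
\ell(\phi)=-\frac1{h_b|\bb S_{d-1}|}\int\mc F\phi(v)\,|v|^{-d-2-\gamma}\de v .
\end{equation}
\end{lemma}

\begin{proof}
After subtracting $\chi_1\phi$, we may assume that $\phi$ vanishes on the unit ball. Let $u=\phi/\zeta$ and $g=\mc Gu$. Then $g$ is continuous, vanishes on the unit ball, and satisfies $|g|\le C\|\phi\|_{\mc D}|v|^{-2\gamma/3}$.

\smallskip\noindent\emph{Step 1. Maximum principle.}
If $w$ is locally Lipschitz and vanishes on the unit ball, then for $\ve\in(0,1]$
\begin{equation}\label{maxp}
\sup|w|\le C_\ve\sup|v|^\ve|\mc Gw(v)| .
\end{equation}
Indeed, suppose the last supremum is at most $1$. By \eqref{bar}, the functions $w_\pm=\pm w+C_\ve(1+|v|)^{-\ve}$ satisfy $\mc Gw_\pm>0$ for $|v|\ge1$. At a maximum point of $w_\pm$ over a ball centered at the origin, $\mc Gw_\pm\le0$. Such a point lies therefore in the unit ball, and \eqref{maxp} follows.

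This proves the bound on $|\phi|_2$. Now apply \eqref{maxp} with $\ve=\gamma/3$ to $u\circ S-u$, where $S$ is a rotation times a number in $(0,1]$. We get
\begin{equation}\label{uc}
\sup|u\circ S-u|\to0\qquad\text{as }S\to I.
\end{equation}

\smallskip\noindent\emph{Step 2. Non-radial modes.}
Define a measure $\Pi$ on $(0,+\infty)$ by
\[
\Pi(f)=\int\big[\cos^2\!\theta\,f(-\log\cos\theta)+\sin^2\!\theta\,f(-\log\sin\theta)\big]\de\beta .
\]
It is absolutely continuous, $\int(\ee^y-1)\Pi(\de y)<+\infty$, and $\int y\,\Pi(\de y)=h_b$. Let $Y$ be a real spherical harmonic of degree $n$. Set $U(x)=\int u(\ee^x\sigma)Y(\sigma)\de\sigma$, and define $G$ from $g$ in the same way. A jump that multiplies $|v|$ by $\ee^{-y}$ turns $v$ by an angle of cosine $\ee^{-y}$, in a uniformly distributed direction. By the Funk--Hecke formula,
\begin{equation}\label{mode}
\int\big[p_n(\ee^{-y})U(x-y)-U(x)\big]\Pi(\de y)=G(x).
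\end{equation}
Here $p_n$ is the Gegenbauer polynomial (Chebyshev if $d=2$), normalized by $p_n(1)=1$.

If $n\ge1$, then $|p_n|<1$ almost everywhere on $(0,1)$. Hence
\[
c_\delta=\int\big(1-\ee^{\delta y}|p_n(\ee^{-y})|\big)\Pi(\de y)>0
\]
for some $\delta\in(0,\gamma/3)$. At a maximum point of $\ee^{\delta x}|U(x)|$ over a half-line $(-\infty,X]$, equation \eqref{mode} gives $c_\delta|U(x)|\le|G(x)|$. Thus $\ee^{\delta x}U(x)$ is bounded, and $U(x)\to0$ as $x\to+\infty$.

\smallskip\noindent\emph{Step 3. Radial mode.}
Let $Y=1$ and $K(y)=\Pi((y,+\infty))\id_{y>0}$. Integrating \eqref{mode} gives $K*U(x)=-\int_{-\infty}^xG$. The Fourier transform of $K$ is $h_b$ at zero and $(ir)^{-1}\int(1-\ee^{-iry})\Pi(\de y)$ at $r\ne0$, so it never vanishes. By Step 1, $U$ is bounded and uniformly continuous. Under these conditions the Wiener--Pitt Tauberian theorem \cite[Thm.~9.7]{Ru} says that $K*U(x)\to l\int K$ implies $U(x)\to l$, as $x\to+\infty$. Hence $U(x)\to-h_b^{-1}\int G$.

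By \eqref{uc} the bounded family $\{u(r\,\cdot)\}_{r>0}$ is equicontinuous on the sphere. Steps 2 and 3 show that its only limit point as $r\to\infty$ is the constant \eqref{ell}.
\end{proof}

\begin{proposition}\label{p:green}
For $\pi\in\ms W_e$, $\phi\in\mc D$ and $t\in[0,T]$,
\begin{equation}\label{green}
\begin{split}
\pi_t(\phi)-\pi_0(\phi)={}&\ell(\phi)\big[\mc E(t)-\mc E(0)\big]\\
&+\int_0^t\Big[\pi_s(\mc F\phi)+\frac12\pi_s\otimes\pi_s(\mc R\phi)\Big]\de s .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi=\phi-\ell(\phi)\zeta$. For each $\delta>0$ we have $|\psi(w)|\le\delta|w|^2+C_\delta|w|$. Apply \eqref{weak} to $\chi_L\psi$ and let $L\to\infty$. By \eqref{rem} and Lemma~\ref{l:apriori}, dominated convergence gives \eqref{green}, provided that the contribution of
\[
\mc F(\chi_L\psi)(v)-\chi_L(v)\mc F\psi(v)=|v|^\gamma\int\sum_{w\in\{\xi,v-\xi\}}\big[\chi_L(w)-\chi_L(v)\big]\psi(w)\de\beta
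\]
vanishes. A term of the sum is zero unless $|v|>L$ and $|w|\le2L$, and then $|\psi(w)|\le(2\delta L+C_\delta)|w|$. For $w=\xi$ we have $|w|=|v|\sin\theta$. For $w=v-\xi$ we have $|v|\le3L$, so $|\chi_L(w)-\chi_L(v)|\le3\sin\theta$. The commutator is thus bounded by
\[
C(\delta L+C_\delta)|v|^{1+\gamma}\id_{|v|>L}\le C(\delta+C_\delta/L)\,L^\gamma\zeta\id_{|v|>L}.
\]
We conclude by \eqref{tail}, letting $L\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection*{The backward equation}
Given $\pi,\tilde\pi\in\ms W_e$, set
\[
\rho_t=\frac{\pi_t+\tilde\pi_t}2,\qquad m_q(t)=\rho_t(\jb v^q),\qquad D_t\phi(v)=\int\mc R\phi(v,v_*)\rho_t(\de v_*).
\]
By \eqref{rem}, $|D_t\phi|_p\le Cm_p(t)[\phi]_p$.

\begin{lemma}\label{l:dual}
For $t_1\in(0,T]$ and $\phi\in X_p$ there are $\phi_t\in X_p$, $t\in[0,t_1]$, jointly continuous in $(t,v)$, such that $[\phi_t]_p\le C[\phi]_p$ and, pointwise,
\[
\phi_t=\phi+\int_t^{t_1}(\mc F+D_s)\phi_s\de s .
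\]
\end{lemma}

\begin{proof}
An index $n$ will refer to the kernel $(|z|\wedge n)^\gamma(b\wedge n)$. Lemma~\ref{l:rem} holds for it uniformly in $n$. In Appendix~\ref{app} we find a norm $\|\cdot\|$ equivalent to $[\,\cdot\,]_p$ and a constant $C$, both independent of $n$, and numbers $\delta_n\downarrow0$, such that
\begin{equation}\label{diss}
\big\|\phi+\delta\mc F_n\phi+\delta\mc R_n\phi(\cdot,v_*)\big\|\le\big(1+C\delta\jb{v_*}^p\big)\|\phi\|
\end{equation}
for all $\phi\in X_p$, $v_*\in\R^d$ and $\delta\in[0,\delta_n]$.

Divide $[0,t_1]$ into intervals of length at most $\delta_n$. Set $\phi^n_{t_1}=\phi$, and in an interval with right endpoint $r$ set
\[
\phi^n_t=\phi^n_r+\int_t^r(\mc F_n+D_{n,s})\phi^n_r\de s .
\]
Averaging \eqref{diss} over $s$ and $v_*$ gives $\|\phi^n_t\|\le\exp\{C\int_0^Tm_p\}\|\phi\|\le C\|\phi\|$. Moreover $|\partial_t\phi^n_t|\le Cm_p(t)\jb v^{p+\gamma}\|\phi\|$. By the Ascoli--Arzel\`a theorem a subsequence converges locally uniformly. The limit solves the equation by dominated convergence. We use $|\nb\phi^n|\le C_{v,v_*}\sin\theta$ in the angular integral, and \eqref{rem} in the other ones.
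\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
We start with (iii). Fix $t_1$ and $\phi$ with $\phi(0)=0$, $|\phi|\le2$ and $|\nabla\phi|\le1$. Set $\nu_t=\pi_t-\tilde\pi_t$.

\smallskip\noindent\emph{Step 1. Time averages belong to $\mc D$.}
Extend the solution in Lemma~\ref{l:dual} by $\phi_t=\phi$ for $t>t_1$. Then $\partial_t\phi_t+\mc F\phi_t=-Z_t$, where $Z_t=D_t\phi_t$ for $t<t_1$ and $Z_t=-\mc F\phi$ for $t>t_1$. Let $\imath_\tau(r)=\tau^{-1}\imath(r/\tau)$, where $\tau\le1$ and $\imath$ is a smooth probability density with compact support in $(0,1)$. Set $\phi^\tau_t=\int\imath_\tau(r)\phi_{t+r}\de r$, and define $Z^\tau_t$ likewise. Since $\mc F$ does not depend on time,
\[
\mc F\phi^\tau_t=-\partial_t\phi_t^\tau-Z_t^\tau .
\]
As $m_p$ is integrable, $t\mapsto\phi_t^\tau$ is smooth with values in $\mc D$, and $\|\partial_t^j\phi^\tau_t\|_{\mc D}\le C_j\tau^{-j-1}$.

\smallskip\noindent\emph{Step 2. Duality.}
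Subtract \eqref{green} for the two solutions. For $\psi\in\mc D$, the map $t\mapsto\nu_t(\psi)-\ell(\psi)\nu_t(\zeta)$ is absolutely continuous with derivative $\nu_t(\mc F\psi+D_t\psi)$. This is bounded by $Cm_p(t)\|\psi\|_{\mc D}$, so the product rule applies to $\psi=\phi^\tau_t$. Since $\phi^\tau_{t_1}=\phi$ and $\ell(\phi)=0$,
\[
\begin{split}
\nu_{t_1}(\phi)={}&\nu_0\big(\phi_0^\tau-\ell(\phi^\tau_0)\zeta\big)-\int_0^{t_1}\ell(\partial_t\phi^\tau_t)\,\nu_t(\zeta)\de t\\
&+\int\imath_\tau(r)\int_0^{t_1}\nu_t\big(D_t\phi_{t+r}-Z_{t+r}\big)\de t\de r .
\end{split}
\]
Call $\Delta$ the quantity in parentheses in (iii). By Lemma~\ref{l:limit} the first line is at most $C\tau^{-2}\Delta$.

For the second line let $q=2+2\gamma/3$ and $K\ge1$. The times $t>t_1-r$ contribute at most $C(K^pr+K^{p-q})$, because $m_p\le K^p+K^{p-q}m_q$. For the other times the integrand is $\nu_t\otimes(\rho_t-\rho_{t+r})(\mc R\phi_{t+r})$. Take a coupling $(v_*,w_*)$ of $\rho_t$ and $\rho_{t+r}$ with $\bb E|v_*-w_*|\le Cr$, and let $M_*=\max\{\jb{v_*},\jb{w_*}\}$. Using \eqref{hold} if $M_*\le K$ and \eqref{rem} otherwise,
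\[
\begin{split}
&|\mc R\phi_{t+r}(v,v_*)-\mc R\phi_{t+r}(v,w_*)|\\
&\qquad\le CK^p\jb v^p|v_*-w_*|^\gamma+CK^{p-q}\big(\jb vM_*^q+\jb v^pM_*^2\big).
\end{split}
\]
Since $|\nu_t|\le2\rho_t$ and $m_q$ is integrable, the second line is at most $C(K^p\tau^\gamma+K^{p-q})$. The choice $K=\tau^{-\gamma/q}$ gives
\[
|\nu_{t_1}(\phi)|\le C\tau^{-2}\Delta+C\tau^{\gamma(q-p)/q}.
\]
Optimizing over $\tau$ proves (iii), and with it uniqueness.

\smallskip\noindent\emph{Step 3. Compactness and existence.}
The paths in $\ms W_e$ are equicontinuous and take values in a compact set. Equation \eqref{weak} passes to the limit, because $\mc A\phi$ is continuous with linear growth. Hence $\ms W_e$ is compact. The map in (ii) is continuous by \eqref{tail} and injective by (iii). This proves (ii).

The first claim in (i) is in Lemma~\ref{l:apriori}. By (ii), existence for a pair $(\mu,\mc E)$ follows from existence for a sequence of pairs with uniformly bounded profiles that converges to it in $\ms P\times L^1$. Lu and Mouhot \cite{LM} proved that a solution with constant energy exists for every initial measure of finite energy, if $\int\sin^2\!\theta\,(1+|\log\sin\theta|)\de\beta<+\infty$. Their test functions are in $C^2_{\mathrm b}$, which is equivalent here by mollification. Apply this to $(1-\frac1n)\mu+\frac1n\delta_{\sqrt n\,w}$, with $w\in\R^d$ fixed. In the limit we get the profile equal to $\mu(\zeta)+|w|^2$ on $(0,T]$. Concatenation gives all step profiles, and these are dense.
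\end{proof}

Formula \eqref{green} also shows how the energy enters. All weak solutions have the same power tail, with amplitude proportional to $\de\mc E$. Cascades of this type were studied formally, for inelastic gases, in \cite{BM}.

\begin{proposition}
For a weak solution $\pi$, $t\in[0,T]$ and $g\in C_{\mathrm c}(\R^d\setminus\{0\})$,
\[
\lim_{R\to\infty}R^{2+\gamma}\int_0^t\pi_s\big(g(\cdot/R)\big)\de s=\frac{\mc E(t)-\mc E(0)}{h_b|\bb S_{d-1}|}\int\frac{g(v)}{|v|^{d+2+\gamma}}\de v .
\]
\end{proposition}

\begin{proof}
By \eqref{tail} and scaling we may take $g$ Lipschitz and supported in $|v|>1$. We first solve $\mc Gu=-\tilde g$, where $\tilde g=|v|^{-2-\gamma}g$. With $b\wedge n$ in place of $b$, we have $\mc G=\kappa_n(Q_n-I)$ for a Markov kernel $Q_n$ that multiplies the function $|v|$ by a number less than one. So $u_n=\kappa_n^{-1}\sum_{j\ge0}Q_n^j\tilde g$ is a continuous solution, vanishing on the unit ball. For these kernels \eqref{maxp} holds for continuous functions, uniformly in $n$. Applied to $u_n$ and $u_n\circ S-u_n$, it gives $|u_n|+|v||\nabla u_n|\le C$.

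A limit point $u$ provides $\phi=\zeta u\in X_2$ with $\mc F\phi=-g$. Apply \eqref{green} to $\phi_R=R^2\phi(\cdot/R)$. We have $\mc F\phi_R=-R^{2+\gamma}g(\cdot/R)$ and $\ell(\phi_R)=\ell(\phi)$. The other terms vanish as $R\to\infty$, since $[\phi_R]_2\le C$ and $\phi_R=0$ for $|v|\le R$. The claim follows from \eqref{ell}.
\end{proof}

\section{Large deviations for Kac model with deterministic initial data}\label{s3}

\subsection*{The model}
From now on we work under the following condition. It implies Assumption~\ref{ass1}, and hard spheres satisfy it.

\begin{assumption}\label{ass2}
$\kappa\coloneqq\int\de\beta<+\infty$, and $b(x)\ge b_0x^{n_0}$ for some $b_0>0$ and $n_0\ge0$.
\end{assumption}

The Kac walk is the jump process on $(\R^d)^N$ in which each unordered pair $\{i,j\}$ undergoes the collision \eqref{rule} at rate $N^{-1}B(v_i-v_j,\omega)\de\omega$. We write $\bb P_{\bs v}$ for its law when it starts from $\bs v$. The empirical measure $\pi^N_t=N^{-1}\sum_i\delta_{v_i(t)}$ is a random element of $D([0,T];\ms P)$, with the Skorokhod topology. The energy per particle $\pi_t^N(\zeta)$ is constant in time.

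\subsection*{The rate function}
Let $\bs v^N$ be a sequence of initial configurations, with energy per particle $e_N$. For $0<x\le e_N$ set
\[
k_N(x)=\min\Big\{|A|:\sum_{i\in A}|v^N_i|^2\ge Nx\Big\},\qquad H_N(x)=k_N(x)\Big(1+\log\frac N{k_N(x)}\Big).
\]
Set also $H_N(0)=0$, and $H_N(x)=+\infty$ for $x>e_N$. Then $H_N$ is non-decreasing.

\begin{assumption}\label{ass3}
The configurations $\bs v^N$ and the speed $a_N$ satisfy:
\begin{itemize}
\item[(i)] $\pi^N_0\to\mu$ in $\ms P$ and $e_N\to e<+\infty$;
\item[(ii)] $a_N\to+\infty$, $a_N/N\to0$ and $N^{\gamma/2}/a_N\to\lambda\in[0,+\infty]$;
\item[(iii)] $H_N/a_N\to H$ at the continuity points of a non-decreasing, left-continuous $H\colon[0,+\infty)\to[0,+\infty]$ with $H(0)=0$.
\end{itemize}
\end{assumption}

These conditions only name the limits. If $e_N$ is bounded and $1\ll a_N\ll N$, then by Helly's theorem every subsequence has a further subsequence that satisfies them. All statements below hold along subsequences. Note that
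\begin{equation}\label{kon}
k_N(x)=o(N)\qquad\text{for }0<x<e-\mu(\zeta).
\end{equation}
Indeed, for each $R$ at most $Ne_N/R^2$ particles are faster than $R$, and for large $N$ their energy exceeds $Nx$.

Let $\ms W_{e,\mu}=\{\pi\in\ms W_e:\pi_0=\mu\}$. With the convention $\infty\cdot0=0$, define
\[
J_e(\pi)=\kappa\int_0^T\big(e-\mc E(t)\big)^{\gamma/2}\de t,
\]
\[
I(\pi)=\begin{cases}H\big(e-\mc E(0^+)\big)+\lambda J_e(\pi)&\text{if }\pi\in\ms W_{e,\mu},\\+\infty&\text{otherwise.}\end{cases}
\]
By Theorem~\ref{class}, $\ms W_{e,\mu}$ is compact, $J_e$ is continuous on it, and $e-\mc E(0^+)=\sup_\tau\tau^{-1}\int_0^\tau(e-\mc E)$ is lower semicontinuous. Hence $I$ has compact level sets.

\begin{theorem}\label{main}
Under Assumptions~\ref{ass2} and~\ref{ass3}, the law of $\pi^N$ under $\bb P_{\bs v^N}$ satisfies a large deviation principle with speed $a_N$ and good rate function $I$. That is, for each closed $\mc C$ and each open $\mc O$ in $D([0,T];\ms P)$,
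\begin{align*}
\varlimsup_{N\to\infty}\frac1{a_N}\log\bb P_{\bs v^N}(\pi^N\in\mc C)&\le-\inf_{\mc C}I,\\
\varliminf_{N\to\infty}\frac1{a_N}\log\bb P_{\bs v^N}(\pi^N\in\mc O)&\ge-\inf_{\mc O}I.
\end{align*}
\end{theorem}

\begin{remark}\label{r:lln}
By Theorem~\ref{class}, $J_e$ has a single zero $\pi^*$ in $\ms W_{e,\mu}$, whose energy is $e$ at all positive times. Take $a_N=N^{\gamma/2}$. Under condition (i) alone, the upper bound shows that $\pi^N$ lies outside a given neighborhood of $\pi^*$ with probability at most $\exp\{-cN^{\gamma/2}\}$ for large $N$. This law of large numbers needs neither higher moments nor the entropic chaoticity used in \cite{BBO}.
\end{remark}

\begin{remark}
Suppose $\bar x=e-\mu(\zeta)>0$, and that $n_N=o(N)$ particles share the energy $N\bar x$ equally. If $n_N\log N\ll N^{\gamma/2}$, then $I=J_e$ on $\ms W_{e,\mu}$ at speed $N^{\gamma/2}$. If $n_N\log N\gg N^{\gamma/2}$, then $I=(e-\mc E(0^+))/\bar x$ on $\ms W_{e,\mu}$ at speed $n_N\log(N/n_N)$.
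\end{remark}

\section{Proof of the upper bound}\label{s4}

We first reduce to weak solutions. We then bound the probability of keeping energy at large velocities, and that of concentrating it. In this section and the next, all configurations have energy per particle at most $\bar e=e+1$, and constants may depend on $\bar e$.

\begin{lemma}\label{l:sol}
For $e',\delta>0$ there is $c>0$ with the following property. For large $N$ and all $\bs v$ with energy per particle at most $e'$, the uniform distance of $\pi^N$ from $\ms W_{e'}$ exceeds $\delta$ with $\bb P_{\bs v}$ probability at most $\ee^{-cN}$.
\end{lemma}

\begin{proof}
For any path let $M^\phi_t$ be the difference of the two sides of \eqref{weak}. Let $\{\phi_j\}$ be dense, for locally uniform convergence, in $\{|\phi|\le1,|\nabla\phi|\le1\}$. Consider a sequence of paths with energy at most $e'$ along which $\sup_t|M_t^{\phi_j}|\to0$ for each $j$. As in Step 3 of the proof of Theorem~\ref{class}, a subsequence converges uniformly to an element of $\ms W_{e'}$. So there are $n$ and $\eta>0$ such that the event in the statement implies $\sup_t|M_t^{\phi_j}|>\eta$ for some $j\le n$. For the Kac walk, $M^{\phi_j}$ is a martingale with jumps at most $4/N$ and jump rate at most $CN$. The exponential martingale inequality concludes the proof.
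\end{proof}

For bounded continuous $\psi$ set $\Phi_\psi(v,v_*)=|v-v_*|^\gamma\int(1-\ee^{-\nb\psi})\de\beta$. The process
\begin{equation}\label{mart}
\exp\Big\{N\pi^N_0(\psi)-N\pi^N_t(\psi)+\frac1N\int_0^t\sum_{\{i,j\}}\Phi_\psi(v_i,v_j)\de s\Big\}
\end{equation}
is a martingale with mean one, see \cite[App.~1]{KL}.

\subsection*{The cost of holding energy}
For $K\ge1$ let
\[
G_K(x)=x^{\gamma/2}\int\big(1-\exp\{-Kx^{1-\gamma/2}\sin^2\!\theta\}\big)\de\beta .
\]
This function is continuous and increasing, and $G_K(x)\uparrow\kappa x^{\gamma/2}$ as $K\uparrow\infty$. It is subadditive because $G_K(x)/x$ decreases.

\begin{lemma}\label{l:hold}
The following bounds hold uniformly in $N\ge2$ and $\bs v$.
\begin{itemize}
\item[(i)] For $K,R\ge1$,
\[
\log\bb E_{\bs v}\exp\Big\{N^{\gamma/2}\int_0^T\sum_{i:|v_i|\ge R}G_K\Big(\frac{|v_i|^2}N\Big)\de t\Big\}\le C_K\big(1+N^{\gamma/2}R^{-\gamma}\big).
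\]
\item[(ii)] For $\eta>0$ there are $R_0\ge1$ and $c>0$ such that, for all $V\ge R_0$,
\[
\bb P_{\bs v}\Big(\int_0^T\pi^N_t\big(\zeta\id_{R_0\le|v|\le V}\big)\de t\ge\eta\Big)\le\exp\{-cNV^{\gamma-2}\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi=\min\{\ve\psi_R,A\}$, with $\ve,A>0$. Then $|\nb\psi|\le2A$. The map $y\mapsto1-\ee^{-y}$ vanishes at zero and is Lipschitz on $[-2A,2A]$. So the proof of Lemma~\ref{l:rem} gives
\[
|\Phi_\psi(v,v_*)-\Phi_\psi(v,0)-\Phi_\psi(v_*,0)|\le C_A\ve R^{-\gamma}\jb v^2\jb{v_*}^2 .
\]
Since $0\le\pi^N_t(\psi)\le\ve\bar eR^{-\gamma}$, the martingale \eqref{mart} yields
\begin{equation}\label{fk}
\log\bb E_{\bs v}\exp\Big\{\frac{N-1}N\int_0^T\sum_i\Phi_\psi(v_i,0)\de t\Big\}\le C_A\ve NR^{-\gamma}.
\end{equation}
As $\psi/\zeta$ decreases in $|v|$, we have $\Phi_\psi(\cdot,0)\ge0$. If $|v|\ge R$ and $\ve|v|^{2-\gamma}\le A$, then \eqref{bar} gives
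\begin{equation}\label{phil}
\Phi_\psi(v,0)\ge|v|^\gamma\int\big(1-\exp\{-c_\gamma\ve|v|^{2-\gamma}\sin^2\!\theta\}\big)\de\beta .
\end{equation}

For (i) take $\ve=KN^{\gamma/2-1}/c_\gamma$ and $A=K\bar e/c_\gamma$. Then $\ve|v_i|^{2-\gamma}\le A$ for all $i$, and the right side of \eqref{phil} is $N^{\gamma/2}G_K(|v|^2/N)$. Removing the factor $(N-1)/N$ costs a constant, since $G_K(x)\le\kappa Kx$.

For (ii) take $\ve=V^{\gamma-2}$ and $A=1$. For $|v|\le V$ the right side of \eqref{phil} is at least $c'\ve|v|^2$. By \eqref{fk}, the probability is at most $\exp\{-\ve N(c'\eta/2-C_1R_0^{-\gamma})\}$. It remains to choose $R_0$ large.
\end{proof}

\subsection*{The cost of concentrating energy}

\begin{lemma}\label{l:conc}
Let $0<x<e-\mu(\zeta)$, $x'>x$, and let $\ve\in(0,1/2)$ satisfy $\ve(1+\bar e)<x'-x$. There are $V_N\to\infty$, with $NV_N^{\gamma-2}/H_N(x)\to\infty$, such that for large $N$
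\[
\bb P_{\bs v^N}\Big(\sup_{t\le T}\pi_t^N\big(\zeta\id_{|v|>V_N}\big)\ge x'\Big)\le N\exp\{-(1-2\ve)H_N(x)\}.
\]
\end{lemma}

\begin{proof}
Let $k=k_N(x)$, and let $r$ be the $k$-th largest initial speed. Set
\[
R^2=\max\{r^2,\ve N/k\},\qquad A=(1-\ve)\log R^2,\qquad V_N=R^{1+\gamma/2}.
\]
Then $\ve N/k\le R^2\le\bar eN/k$, so $R\to\infty$ by \eqref{kon}. Since $NV_N^{\gamma-2}=NR^{-2}R^{\gamma^2/2}$, the claims on $V_N$ follow. We use \eqref{mart} with
\[
\psi(v)=A\,F(|v|^2/R^2),\qquad F(y)=(1-\ve)\min\{y,1\}+\frac{\ve y}{1+y}.
\]

\smallskip\noindent\emph{Step 1. The compensator.}
We show that, for large $N$ and every configuration,
\begin{equation}\label{comp}
\frac1N\sum_{\{i,j\}}\Phi_\psi(v_i,v_j)\ge-NR^{-3}.
\end{equation}
Let $|v_*|\le|v|$, $y=|v|^2/R^2$ and $Y=\min\{y,1\}^2$. If $y\le1/4$, we may subtract $A\zeta/R^2$ from $\psi$ when computing $\nb\psi$. On the ball of radius $\sqrt2|v|$ the resulting function is $O(AY)$, with gradient $O(AY/|v|)$. If $y>1/4$, we use instead $\psi\le A$ and $|\nabla\psi|\le CA/R$. In both cases $|\nb\psi|\le CAY$.

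Since $F$ is increasing and subadditive, $\psi(v')+\psi(v_*')\ge\psi(v)$. Hence $-\nb\psi\le\psi(v_*)$. By $F(y)\le\min\{y,1\}$ and the convexity of the exponential, $\ee^{\psi(v_*)}\le1+R^{-2\ve}|v_*|^2$. Therefore
\begin{equation}\label{any}
\Phi_\psi(v,v_*)\ge-CA|v|^\gamma Y\big(1+R^{-2\ve}|v_*|^2\big).
\end{equation}

Suppose now $|v_*|\le A$ and $|v|\ge A^4$. For a collision of $v$ with a particle at rest,
\[
\nb\psi\ge\ve A\,\frac{y^2\sin^2\!\theta\cos^2\!\theta}{(1+y\sin^2\!\theta)(1+y)}\ge Y\sin^2\!\theta
\]
once $\ve A\ge8$. Couple it with the collision of $v$ and $v_*$, as in \eqref{coup}. By the gradient bounds above, $\nb\psi$ changes by at most $CA^2Y/\min\{|v|,R\}\le CA^{-2}Y$. For large $N$ we conclude that
\begin{equation}\label{slow}
\Phi_\psi(v,v_*)\ge c|v|^\gamma Y.
\end{equation}

Assign each pair to its faster particle $i$, breaking ties arbitrarily. At most $N\bar e/A^2\le N/2$ particles are faster than $A$. If $|v_i|\ge A^4$, then by \eqref{any} and \eqref{slow} the pairs assigned to $i$ contribute to \eqref{comp} at least
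\[
|v_i|^\gamma Y_i\big[c/2-CA(A^{-2}+R^{-2\ve})\big]\ge0 .
\]
If $|v_i|<A^4$, then by \eqref{any} they contribute at least $-CA^{21}R^{-4}\ge-R^{-3}$. This proves \eqref{comp}.

\smallskip\noindent\emph{Step 2. The increment.}
Let $y_i=|v_i(t)|^2/R^2$ and $W_t=\sum_i(y_i-F(y_i))$. By conservation of energy, $N\pi_0^N(\psi)-N\pi_t^N(\psi)=A(W_t-W_0)$. Moreover
\[
(y-1)^+\le y-F(y)\le(y-1)^++\ve y .
\]
At time zero only the $k-1$ fastest particles can have $y_i>1$, and their energy is less than $Nx$. Either all of them have $y_i\ge1$, or $k=\ve N/R^2$. In both cases
\[
W_0\le NR^{-2}\big(x+\ve+\ve\bar e\big)-(k-1).
\]
If $\pi^N_t(\zeta\id_{|v|>V_N})\ge x'$, then $W_t\ge NR^{-2}(1-R^{-\gamma})x'$. By the choice of $\ve$, for large $N$ this gives $A(W_t-W_0)\ge A(k-1)+TNR^{-3}$. By \eqref{comp} the martingale \eqref{mart} is then at least $\ee^{A(k-1)}$. By Doob's inequality this has probability at most $\ee^{-A(k-1)}$. Finally, $\ee^A\le N$ and $Ak\ge(1-2\ve)H_N(x)$ for large $N$.
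\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, upper bound]
By Lemma~\ref{l:sol} and compactness, the complement of any neighborhood of $\ms W_{e,\mu}$ has probability at most $\ee^{-cN}$ for large $N$. Since $a_N=o(N)$ and $\ms W_{e,\mu}$ is compact, a local estimate is enough. Fix $\pi\in\ms W_{e,\mu}$, and let $\Omega[s,s']$ be the event that $\dist(\pi_t^N,\pi_t)<\delta$ for all $t\in[s,s']$. We must show
\begin{equation}\label{local}
\lim_{\delta\downarrow0}\varlimsup_{N\to\infty}\frac1{a_N}\log\bb P_{\bs v^N}\big(\Omega[0,T]\big)\le-I(\pi).
\end{equation}
We may assume $\mc E(0^+)<e$, as otherwise $I(\pi)=0$. For $R\ge1$, if $\dist(\pi^N_t,\pi_t)<\delta$ then
\begin{equation}\label{hid}
\pi_t^N(\zeta\id_{|v|\ge R})\ge e_N-\pi^N_t(\zeta\wedge R^2)\ge e_N-\mc E(t)-2R^2\delta .
\end{equation}

Take $0<x<x'<x''<e-\mc E(0^+)$, with $H$ continuous at $x$. Let $\ve$ be as in Lemma~\ref{l:conc}, and let $\tau>0$ be so small that $e-\mc E(\tau)>x''$. Let $R_0$ be given by Lemma~\ref{l:hold}(ii) with $\eta=\tau(x''-x')$. For small $\delta$ and large $N$, \eqref{hid} shows that on $\Omega[0,\tau]$ the energy above $R_0$ stays larger than $x''$ until time $\tau$. So either the energy above $V_N$ reaches $x'$, or the event in Lemma~\ref{l:hold}(ii) occurs with $V=V_N$. Thus
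\[
\bb P_{\bs v^N}\big(\Omega[0,\tau]\big)\le2N\exp\{-(1-2\ve)H_N(x)\}.
\]

Next use the Markov property at time $\tau$, Lemma~\ref{l:hold}(i), the subadditivity of $G_K$ and \eqref{hid}. The logarithm of the conditional probability of $\Omega[\tau,T]$ is at most
\[
C_K-N^{\gamma/2}\Big[\int_\tau^TG_K\big((e_N-\mc E(t)-2R^2\delta)^+\big)\de t-C_KR^{-\gamma}\Big].
\]
Choose in this order $\tau$ small, $K$ large, $R$ large and $\delta$ small. For large $N$ the bracket then exceeds $(1-\ve)J_e(\pi)>0$. Multiplying the two estimates,
\[
\log\bb P_{\bs v^N}\big(\Omega[0,T]\big)\le-(1-2\ve)\big[H_N(x)+N^{\gamma/2}J_e(\pi)\big]
\]
for large $N$. We get \eqref{local} by letting $\ve\downarrow0$ and $x\uparrow e-\mc E(0^+)$.
\end{proof}

\section{Proof of the lower bound}\label{s5}

We prescribe the collisions of a few \emph{active} particles and leave the others free. Call a particle \emph{slow} if $|v|^2\le2\bar e$. There are always at least $N/2$ slow particles. By Assumption~\ref{ass2}, for all $z\ne0$, $\omega_0\in\bb S_{d-1}$ and $\delta\le1$,
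\begin{equation}\label{cap}
\beta\big(|\omega-\omega_0|\le\delta\big)\ge c\,\delta^{d-1+n_0}.
\end{equation}
If at most $n$ particles are active, then by H\"older's inequality the collisions involving them have total rate at most
\[
\Lambda(n)=2\kappa n(N\bar e/n)^{\gamma/2}.
\]
Suppose that some of these collisions are declared \emph{good}. Suppose also that, from a stopping time until the next collision of an active particle, the good ones have total rate at least $\lambda_0$. Then that collision is good and occurs within time $1/\Lambda(n)$ with conditional probability at least
\begin{equation}\label{next}
\int_0^{1/\Lambda(n)}\lambda_0\,\ee^{-\Lambda(n)t}\de t\ge\frac{\lambda_0}{2\Lambda(n)} .
\end{equation}
When we \emph{prescribe} a collision, we mean this event.

\subsection*{Gathering the energy on one particle}
Two particles with orthogonal velocities can pass all their energy to one of them. Moreover, a velocity can be turned by many grazing collisions with little loss of energy. We perform both operations on all active particles in parallel. The freedom in the order of the collisions is what produces $\log(N/k)$ rather than $\log N$.

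\begin{proposition}\label{p:gather}
Let $0<x'<x<e-\mu(\zeta)$. There are times $\tau_N\to0$ such that
\[
\log\bb P_{\bs v^N}\Big(\max_i|v_i(\tau_N)|^2\ge Nx'\Big)\ge-(1+o(1))H_N(x)-o(N^{\gamma/2}).
\]
\end{proposition}

\begin{proof}
Initially the $k=k_N(x)$ fastest particles are active. Fix an integer $L_0\ge100$ and two orthogonal unit vectors $u_1,u_2$. We proceed in generations $j=1,\dots,\lceil\log_2k\rceil$. Set
\[
n_j=\lceil2^{1-j}k\rceil\le2^{2-j}k,\qquad L_j=L_0j^2 .
\]
Generation $j$ starts with at most $n_j$ active particles. Write $n=n_j$ and $L=L_j$.

\smallskip\noindent\emph{Step 1. Selection.}
Deactivate the particles with $|v|^2<N/(Ln)$. This removes energy at most $N/L$. By \eqref{kon}, for large $N$ and all $j$, the remaining speeds $r$ satisfy $\sqrt{2\bar e}\le r/L^2$. Split the remaining particles into two groups of the same size $l\le\lfloor n/2\rfloor=n_j-n_{j+1}$. At most one is left over, and it stays active. The targets of the two groups are $u_1$ and $u_2$.

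\smallskip\noindent\emph{Step 2. Turning.}
Consider a particle with velocity $r\sigma_0$, $|\sigma_0|=1$, and target $u$. Take equally spaced points $\sigma_0,\dots,\sigma_L=u$ on a shortest arc of a great circle. Let $\omega_h$ be a unit vector in the plane of the circle, orthogonal to $\sigma_h$. The $h$-th collision of the particle is good if the partner is slow and $|\omega-\omega_h|\le L^{-2}$.

If the partners were at rest and $\omega=\omega_h$, the velocity after $h$ collisions would be $r_h\sigma_h$, with $r\ge r_h\ge r\cos^L(\pi/L)\ge r(1-5/L)$. By \eqref{rule}, each good collision increases the distance from this sequence by at most $3r/L^2$. Hence the speed stays above $r/2$, and the final velocity is within $8r/L$ of $ru$.

We prescribe $L$ rounds. In round $h$ each of the $2l$ particles makes its $h$-th good collision, in any order. When $i$ of them are still waiting, \eqref{cap} shows that the good rate is at least $iL^{-C}(N/n)^{\gamma/2}$. By \eqref{next}, the next collision is as prescribed with probability at least $L^{-C}i/n$. Since $\prod_{i\le2l}(i/n)\ge n!/n^n\ge\ee^{-n}$, all the rounds succeed with probability at least $\exp\{-CnL^2\}$.

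\smallskip\noindent\emph{Step 3. Merging.}
Now a collision is good if it involves one particle from each group, neither has merged yet, and $|\omega-u_2|\le L^{-2}$. Let $r,r_*$ be their speeds before Step 2. By \eqref{rule}, the first particle comes out within $9(r+r_*)/L$ of $ru_1+r_*u_2$. Its energy is thus at least $(1-30/L)(r^2+r_*^2)$. We deactivate the second particle.

We prescribe $l$ such collisions. When $i$ particles are waiting in each group, the good rate is at least $i^2N^{-1}L^{-C}(N/n)^{\gamma/2}$. The probability \eqref{next} is then at least $L^{-C}(i/n)^2(n/N)$. So this step succeeds with probability at least $(n/N)^l\exp\{-CnL\}$. At most $\lceil n/2\rceil=n_{j+1}$ particles remain active.

\smallskip\noindent\emph{Step 4. Conclusion.}
The active particles lose in total an energy at most $CN\sum_jL_j^{-1}$. For large $L_0$ this is less than $N(x-x')$. So at the end there is one active particle, with energy at least $Nx'$. Since $\log(k/n_j)\le j$, minus the logarithm of the probability of success is at most
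\[
\sum_j\Big[(n_j-n_{j+1})\log\frac N{n_j}+Cn_jL_j^2\Big]\le k\log\frac Nk+C_{L_0}k=(1+o(1))H_N(x).
\]
The total time is at most
\[
\tau_N\coloneqq\sum_j\frac{(L_j+1)n_j}{\Lambda(n_j)}\le C_{L_0}(k/N)^{\gamma/2}.
\]
We finally ask that the last particle does not collide until time $\tau_N$. This has probability at least $\exp\{-\Lambda(1)\tau_N\}=\exp\{-o(N^{\gamma/2})\}$.
\end{proof}

\subsection*{Releasing the energy}

\begin{proposition}\label{p:release}
Let $X\colon[0,T]\to(0,x')$ be a non-increasing step function, and let $\eta>0$. For all large $R$, uniformly over $\bs v$ with $\max_i|v_i|^2\ge Nx'$,
\[
\begin{split}
&\log\bb P_{\bs v}\Big(\int_0^T\big|\pi^N_t\big((\zeta-R^2)^+\big)-X(t)\big|\de t\le\eta\Big)\\
&\qquad\ge-N^{\gamma/2}\Big(\kappa\int_0^TX(t)^{\gamma/2}\de t+o(1)\Big).
\end{split}
\]
\end{proposition}

\begin{proof}
Say $|v_1|^2\ge Nx'$, and let particle $1$ be the only active one. Let $X=X_j$ on $(t_j,t_{j+1})$, where $t_0=0$ and $X_j$ strictly decreases. Fix a small $\delta>0$. At each time $t_j$ choose $\omega_0$ with $|P^\perp_{\omega_0}v_1|^2=NX_j$. Prescribe a collision with a slow partner and $|\omega-\omega_0|\le c\delta$, so that afterwards $\big||v_1|^2/N-X_j\big|\le\delta$. By \eqref{cap} and \eqref{next}, this takes time $O(N^{-\gamma/2})$ and has probability at least $c_\delta>0$.

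Let $\Omega$ be the event that particle $1$ makes these collisions and no others. Its collision rate is at most $\kappa|v_1|^\gamma+C$, so
\begin{equation}\label{pom}
\log\bb P_{\bs v}(\Omega)\ge-N^{\gamma/2}\Big(\kappa\int_0^T(X+\delta)^{\gamma/2}\de t+o(1)\Big).
\end{equation}

It remains to show that, given $\Omega$, the other particles hold little energy. Let $y_t=N^{-1}\sum_{i\ge2}|v_i|^2\id_{|v_i|\ge R}$. For $K\ge1$ and $y\le\bar e$ we have $G_K(y)\ge c_1y$, with $c_1=G_1(\bar e)/\bar e$. By Lemma~\ref{l:hold}(i),
\[
\begin{split}
&\log\bb P_{\bs v}\Big(\Omega,\ \int_0^Ty_t\de t\ge\frac\eta2\Big)\\
&\qquad\le-N^{\gamma/2}\Big(\int_0^TG_K(X-\delta)\de t+\frac{c_1\eta}2-C_KR^{-\gamma}-o(1)\Big).
\end{split}
\]
Choose $K$ large, then $R$ large and $\delta$ small. This probability is then negligible compared with \eqref{pom}. On the rest of $\Omega$ the event in the statement holds for large $N$, because $\pi^N_t((\zeta-R^2)^+)$ lies between $(|v_1|^2-R^2)/N$ and $|v_1|^2/N+y_t$. We conclude by letting $\delta\downarrow0$.
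\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, lower bound]
Let $\pi\in\mc O$ with $I(\pi)<+\infty$. If $\mc E(0^+)=e$, then $\pi=\pi^*$ and $\bb P_{\bs v^N}(\pi^N\in\mc O)\to1$ by Remark~\ref{r:lln}. Otherwise $J_e(\pi)>0$, so $\lambda<+\infty$.

By Theorem~\ref{class}(ii), for all small $\eta>0$ the set $\mc O$ contains every path within uniform distance $\eta$ of some $\hat\pi\in\ms W_{\bar e}$ such that
\begin{equation}\label{near}
\dist(\hat\pi_0,\mu)<\eta,\qquad\|\hat{\mc E}-\mc E\|_{L^1}<4\eta .
\end{equation}
Choose $x'<x<e-\mc E(0^+)$, with $H$ continuous at $x$, and a non-increasing step function $X$ with values in $(0,x')$ and $\|X-(e-\mc E)\|_{L^1}<\eta$. Take $R$ so large that Proposition~\ref{p:release} applies and the right side of \eqref{tail}, for $\ms W_{\bar e}$, is less than $\eta$.

Combine Propositions~\ref{p:gather} and~\ref{p:release} by the Markov property at time $\tau_N$. Since $\tau_N\to0$, we get an event on which
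\[
\int_0^T\big|e-\pi^N_t(\zeta\wedge R^2)-X(t)\big|\de t\le\eta+o(1),
\]
and whose probability is at least
\[
\exp\Big\{-a_N\Big(H(x)+\lambda\kappa\int_0^TX^{\gamma/2}\de t+o(1)\Big)\Big\}.
\]
This is $\ee^{-o(N)}$. By Lemma~\ref{l:sol}, for any $\delta>0$ we may therefore also require that $\pi^N$ is within distance $\delta$ of some $\hat\pi\in\ms W_{\bar e}$. Then $\|\hat{\mc E}-\mc E\|_{L^1}\le3\eta+2R^2T\delta+o(1)$. For small $\delta$ and large $N$, \eqref{near} holds and $\pi^N\in\mc O$. Since $H(x)\le H(e-\mc E(0^+))$, the lower bound follows by letting $\eta\downarrow0$.
\end{proof}

\section{Large deviations for Kac model with canonical initial data}\label{s6}

Let the initial velocities be independent with law $m\in\ms P$, and call $\bb P$ the law of the walk. We assume that
\begin{equation}\label{mt}
\lim_{r\to\infty}r^{-\alpha}\log m(|v|>r)=-c_m,\qquad\alpha\in(0,2),\quad c_m\in(0,+\infty).
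\end{equation}
Let $\lambda=+\infty$, $1$ or $0$ according to whether $\alpha<\gamma$, $\alpha=\gamma$ or $\alpha>\gamma$. For a weak solution $\pi$ with $\pi_0=m$ set
\[
I_m(\pi)=c_m\big(\mc E(T)-\mc E(0)\big)^{\alpha/2}+\lambda\kappa\int_0^T\big(\mc E(T)-\mc E(t)\big)^{\gamma/2}\de t .
\]
Set $I_m=+\infty$ on all other paths. Putting $\alpha=2$ in this formula gives the value found in \cite{BBBC2} for the solutions constructed there.

\begin{theorem}
Under Assumption~\ref{ass2} and \eqref{mt}, the law of $\pi^N$ under $\bb P$ satisfies a large deviation principle with speed $N^{\alpha/2}$ and good rate function $I_m$.
\end{theorem}

\begin{proof}
As in \cite{BBBC2}, we decompose according to the initial energy $e_N=\pi_0^N(\zeta)$. Let $a_N=N^{\alpha/2}$, $e_0=m(\zeta)$ and $A(e)=c_m((e-e_0)^+)^{\alpha/2}$. Then
\[
I_m(\pi)=\inf\big\{A(e)+\lambda J_e(\pi):\ e\text{ such that }\pi\in\ms W_{e,m}\big\}.
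\]
So the level sets of $I_m$ are projections of compact sets. By Nagaev's theorem \cite{Na}, in the form given in \cite[Thm.~1]{GRR}, condition \eqref{mt} implies
\begin{equation}\label{nag}
\lim_{N\to\infty}a_N^{-1}\log\bb P(e_N\ge e)=-A(e),\qquad e>e_0 .
\end{equation}

\smallskip\noindent\emph{Upper bound.}
Let $\mc C$ be closed. By Sanov's theorem there are $\delta_N\to0$ such that the event $\dist(\pi_0^N,m)>\delta_N$ is superexponentially unlikely at speed $a_N$. Fix a large $e^*$ and divide $[0,e^*]$ into closed intervals of length at most $\eta$. For one such interval, consider the configurations with $e_N$ in it and $\dist(\pi_0^N,m)\le\delta_N$. Choose $\bs v^N$ among them that maximizes $\bb P_{\bs v}(\pi^N\in\mc C)$ up to a factor $2$.

Every subsequence has a further one that satisfies Assumption~\ref{ass3}, with $\mu=m$ and some $e$ in the interval. By Theorem~\ref{main}, $H\ge0$ and \eqref{nag}, the exponential rate of the contribution of the interval is at least
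\[
A(e-\eta)+\inf_{\mc C\cap\ms W_{e,m}}\lambda J_e\ge\inf_{\mc C}I_m-c_m\eta^{\alpha/2}.
\]
The event $e_N>e^*$ has rate at least $A(e^*)$. Let $\eta\downarrow0$ and $e^*\uparrow\infty$.

\smallskip\noindent\emph{Lower bound.}
Let $I_m(\pi)<+\infty$ and $e=\mc E(T)$. By \eqref{mt}, for each $\eta>0$ the event $\big||v_1|^2/N-(e-e_0)\big|<\eta$ has probability at least $\exp\{-a_N(A(e)+o(1))\}$. Apply the law of large numbers to the other velocities, and let $\eta$ tend to zero slowly. We get sets of configurations with the same lower bound on the probability, on which uniformly
\[
\pi^N_0\to m,\qquad e_N\to e,\qquad|v_1|^2/N\to e-e_0 .
\]
For any sequence in these sets, $H_N(x)=1+\log N$ for $0<x<e-e_0$ and large $N$. So every limit $H$ vanishes on $[0,e-e_0]$. By Theorem~\ref{main}, uniformly on these sets, a neighborhood of $\pi$ has probability at least $\exp\{-a_N(\lambda J_e(\pi)+o(1))\}$. The product of the two bounds is the claim.
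\end{proof}

\appendix
\section{}\label{app}

We prove \eqref{diss}. Let $r_n(z)=(|z|\wedge n)^\gamma$. Let $\beta_n$ be the measure associated to $b\wedge n$, let $\kappa_n$ be its mass, and set $\delta_n=1/(n^\gamma\kappa_n)$. The norm is $\|\phi\|=\max\{A|\phi|_p,[\phi]_p\}$, with $A\ge1$ chosen below. Assume $\|\phi\|=1$. We have to estimate
\[
\psi(v)=\phi(v)+\delta\mc A_n\phi(v,v_*)-\delta\mc A_n\phi(0,v_*).
\]
Here the coefficient $1-\delta\kappa_nr_n$ of $\phi(v)$ is non-negative.

By \eqref{coup} and $|\nabla r_n|\le r_n/|z|$, the local Lipschitz constant of $\psi$ at $v\ne v_*$ is at most $\jb v^{p-1}+\delta r_n(z)\Gamma$, where
\[
\Gamma=\int\Big[\cos\theta\,\jb{v'}^{p-1}+\sin\theta\,\jb{v_*'}^{p-1}-\jb v^{p-1}+\frac{|\nb\phi|}{|z|}\Big]\de\beta_n .
\]
Let $\eta\le1/2$, and suppose first $\jb{v_*}\le\eta|v|$. From $|v'|^2=|v|^2-|\xi|^2-2v_*\cdot\xi$ and $v'_*=v_*+\xi$ we get
\[
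\jb{v'}^2\le(\cos^2\!\theta+C\eta\sin\theta)\jb v^2,\qquad\jb{v_*'}\le(\sin\theta+2\eta)\jb v .
\]
Moreover $|\nb\phi|/|z|\le C\jb v^{p-1}\min\{\sin\theta,1/A\}$. Since $\beta_1\le\beta_n\le\beta$,
\[
\frac\Gamma{\jb v^{p-1}}\le-\int\big(1-\cos^p\!\theta-\sin^p\!\theta\big)\de\beta_1+C\int\big(\eta\sin\theta+\min\{\sin\theta,1/A\}\big)\de\beta .
\]
The first integral is positive because $p>2$. We fix $\eta$ small and $A$ large, so that $\Gamma\le0$.

If instead $\jb{v_*}>\eta|v|$, the integrand in $\Gamma$ is at most $C\jb{v_*}^{p-1}\sin\theta$, and $r_n\le C\jb{v_*}$. In both cases $r_n\Gamma\le C\jb{v_*}^p$. Hence $[\psi]_p\le1+C\delta\jb{v_*}^p$.

For the other part of the norm, note that $|\phi(w)|\le|w|^p/A+C|w|$. We use this at $w=\xi$, and $|\phi(w)|\le(1+|w|^p)/A$ at $w=v$ and $w=v-\xi$. Since $\cos^p\theta+\sin^p\theta\le1$,
\[
|\phi(v)+\delta\mc F_n\phi(v)|\le\frac{1+|v|^p}A+C\delta|v|^{1+\gamma}.
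\]
Together with \eqref{rem}, this gives $A|\psi|_p\le1+CA\delta\jb{v_*}^p$, and \eqref{diss} is proved.

\end{document}
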